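\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fS}{\mathfrak S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\PP}{\mathbb P}
\newcommand{\rN}{\mathrm N_+}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
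\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\TS}{\mathrm{TS}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\id}{\mathrm{id}}

\title{Covariants on the commuting scheme\\ of symplectic and other simple Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the restriction theorem of Chen and Ng\^o for the commuting scheme of $\mathfrak{sp}_{2n}$ from invariant functions to covariants with values in any small representation. This range is optimal. We then determine all simple Lie algebras and irreducible representations with a zero weight for which such a theorem holds for every number of commuting elements. They are the small representations in types $A$ and $C$, the vector representation in type $B$, and the $7$-dimensional representation of $G_2$.
\end{abstract}

\section{The Chevalley restriction theorem for covariants}

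Let $k$ be an algebraically closed field, of characteristic zero except at the end of Section \ref{levi}. Let $G$ be a connected reductive group over $k$ with maximal torus $T$ and Weyl group $W$, and let $\fg$, $\ft$ be the Lie algebras of $G$, $T$. For $d\geq 1$, the commuting scheme $\fC^d_\fg$ is the closed subscheme of $\fg^d$ cut out by the equations $[x_i,x_j]=0$. If $E$ is a finite dimensional representation of $G$, the equivariant morphisms $\fC^d_\fg\to E$ form the module of covariants $\Cov_G(E)=(k[\fC^d_\fg]\otimes E)^G$. Restriction to $\ft^d$ gives a map
\[ c_E:\Cov_G(E)\to (k[\ft^d]\otimes E^T)^W, \]
and we ask when it is an isomorphism. The map $c_E$ is compatible with direct sums of representations and products of groups, and is unchanged by isogenies. If $E$ is irreducible and $E^T=0$, the center of $G$ acts nontrivially on $E$ and both sides vanish. The question therefore concerns a simple Lie algebra and an irreducible representation with $E^T\neq 0$.

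For the trivial representation, Chen and Ng\^o \cite{CN1,CN2} conjectured that the answer is always positive. It is positive for $\GL_n$ by Vaccarino \cite{Va} and Domokos \cite{Do}, for $\Sp_{2n}$ by the main theorem of \cite{CN2}, and for $d=2$ by Li, Nadler and Yun \cite{LNY}.

For other representations, the results we know of assume $d\leq 2$. One calls $E$ \emph{small} if its weights lie in the root lattice and none of them is twice a root. For $d=1$ the map $c_E$ is injective, and Broer \cite{Br} proved that it is surjective if and only if $E$ is small. For $d=2$ and $E$ small, Ginzburg \cite[Theorem 1.6.1]{Gi} obtained an isomorphism with $\fC^2_\fg$ replaced by the normalization of the underlying variety, and Sempliner and Yang \cite{SY} have recently shown that $\fC^2_\fg$ is itself normal. This route is closed for $d\geq 3$, as $\fC^d_\fg$ is then reducible in general. We will prove the following.

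\begin{theorem}\label{main}
Let $\fg$ be simple and let $E$ be irreducible with $E^T\neq 0$.
\begin{enumerate}
\item The map $c_E$ is an isomorphism for every $d$ in the following cases:
\begin{itemize}
\item $\fg$ is of type $A_n$ or $C_n$ and $E$ is small;
\item $\fg$ is of type $B_n$ and $E$ is the vector representation;
\item $\fg$ is of type $G_2$ and $E$ has dimension $7$.
\end{itemize}
\item In all other cases, $c_E$ is not an isomorphism for any $d\geq 5$. More precisely, if $E$ is not small then $c_E$ is never surjective. If $E$ is small and not listed above, then $c_E$ is not injective for $d\geq 3$ in type $G_2$, for $d\geq 4$ in types $B_n$ ($n\geq 3$) and $F_4$, and for $d\geq 5$ in types $D_n$ ($n\geq 4$), $E_6$, $E_7$ and $E_8$.
\end{enumerate}
For a fixed root system, highest weight and $d$, the same statements hold in every sufficiently large characteristic.
\end{theorem}

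The theorem of \cite{CN2} is the case of the trivial representation in type $C$. As in that paper, we construct an inverse of the restriction map out of the Pfaffian. The new input is a polynomiality property of the Pfaffian, which takes the place of its multiplicativity.

The non-injectivity statements come from the ring attached to two odd elements of $\fg$ by Cachazo, Douglas, Seiberg and Witten \cite{CDSW}, and rest on a nonvanishing result of Witten \cite{Wi} and Etingof and Kac \cite{EK}. Invariant classes for $\mathfrak{so}_7$ that vanish on the Cartan subalgebra have been found in the super setting by Chang and Lin \cite{CL}; see also \cite{Ch,KLM}. For the trivial representation of $\SO_N$ with $N\geq 7$, part 2 contradicts the characteristic zero statement of \cite[Theorem 1.2]{SXX}, though not its analogue for the reduced scheme. For this reason we include a proof of the nonvanishing result.

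With the results quoted for $d\leq 2$, Theorem \ref{main} answers the question for every $d$ in types $A$, $C$ and $G_2$. For small $E$ outside the list, it does not cover $d=3$ in types $B$ and $F_4$, nor $d=3,4$ in types $D$ and $E$. We do not make the bound on the characteristic explicit.

\section{The determinant construction}\label{det}

Let $A=k[\fC^d_\fg]$, with universal point $(x_1,\ldots,x_d)$. Let $S=k[X_1,\ldots,X_d]$ and $\fm=(X_1,\ldots,X_d)$. The involution $\tau:X_i\mapsto -X_i$ has eigenspaces $S^\pm$, and we put $\fm^+=\fm\cap S^+$. We write $\TS^m$ for the symmetric tensors of degree $m$.

For every representation $V$ of $G$, the algebra $S$ acts on $A\otimes V$, with $X_i$ acting by $x_i$. If $V$ has an invariant nondegenerate bilinear form, the adjoint of $a\in S$ is $\tau(a)$. Over $\ft^d$, the element $a$ acts on the space of weight $\lambda$ by the function $a(\lambda)=a(\lambda(x_1),\ldots,\lambda(x_d))$. For a classical group with standard weights $\epsilon_1,\ldots,\epsilon_n$, we identify $S^{\otimes n}$ with $k[\ft^d]$ by $a_1\otimes\cdots\otimes a_n\mapsto\prod_j a_j(\epsilon_j)$.

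For a classical group $G\subset \GL(V)$ and a direct summand $E$ of a mixed tensor power of $V$, generators of $\Cov_G(E)$ are obtained as in Procesi \cite{Pr}. By linear reductivity every covariant extends to $\End(V)^d$, and so is a sum of specializations of multilinear covariants. These are invariant tensors, and are described by the first fundamental theorem \cite{We}. In each basic invariant tensor the matrices are strung into words, some of which close up into traces. On the commuting scheme every word is, up to sign, a monomial of $S$.

\begin{proposition}\label{typeA}
If $E$ is a small representation of $\SL_n$, then $c_E$ is an isomorphism.
\end{proposition}

\begin{proof}
We may work with $G=\GL(V)$, $\dim V=n$, since this only tensors $c_E$ with a polynomial ring. Consider first $E=\Hom(V^{\otimes n},\Lambda^nV)$. The space $E^T$ is a direct sum of lines permuted simply transitively by $W$, so evaluation at the standard basis $(e_1,\ldots,e_n)$ identifies the target of $c_E$ with $S^{\otimes n}$. Define $s:S^{\otimes n}\to\Cov_G(E)$ by
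\[ s(a_1\otimes\cdots\otimes a_n)(u_1,\ldots,u_n)=a_1u_1\wedge\cdots\wedge a_nu_n. \]
Then $c_E\circ s=\id$. By the first fundamental theorem, $\Cov_G(E)$ is spanned by products of traces with elements of the image of $s$. This image is stable under multiplication by traces, because
\begin{equation}\label{trace}
\tr(a)\,u_1\wedge\cdots\wedge u_n=\sum_j u_1\wedge\cdots\wedge au_j\wedge\cdots\wedge u_n .
\end{equation}
Hence $s$ is surjective and $c_E$ is an isomorphism.

Now let $\lambda_1\geq\cdots\geq\lambda_n$ be the highest weight of a small irreducible representation, with $\sum\lambda_j=0$. If $\lambda_1\geq2$ and $\lambda_n\leq-2$, all proper partial sums of $\lambda$ are at least $2$, so $2\epsilon_1-2\epsilon_n$ is a weight. This being excluded, we may assume $\lambda_1\leq1$ after applying the automorphism $x\mapsto -x^t$. Our representation is then a summand of $\Hom(V^{\otimes n},\Lambda^nV)$.
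\end{proof}

\section{Polynomiality property of the Pfaffian}

Let $(V,\omega)$ be a symplectic space with symplectic basis $e_1,f_1,\ldots,e_n,f_n$. We write $g^\dagger$ for the adjoint of $g\in\End(V)$, and $\fg^+$ for the space of self-adjoint endomorphisms. An element $a\in\fg^+$ determines an alternating form and a bivector,
\[ \omega_a(u,v)=\omega(au,v),\qquad \beta_a=\frac12\sum_j(ae_j\wedge f_j+e_j\wedge af_j). \]
For every $g\in\End(V)$ we have
\begin{equation}\label{transform}
\Lambda^2(g)\beta_a=\beta_{gag^\dagger}.
\end{equation}
The Pfaffian norm of \cite{CN2} is defined by $\omega_a^n=\rN(a)\,\omega^n$, and satisfies $\rN(a)^2=\det(a)$.

Let $*:\Lambda^jV\to\Lambda^{2n-j}V^*$ be the isomorphism given by contraction with $\omega^n/n!$. Fix integers $i,m\geq0$ with $i+m=n-1$. For invertible $a\in\fg^+$ and $u\in V$ we have the following form of Cramer's rule, with a sign depending only on $i$ and $n$:
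\begin{equation}\label{cramer}
*\Big(\rN(a)\;a^{-1}u\wedge\frac{\beta_{a^{-1}}^i}{i!}\Big)=\pm\,\omega(u,\cdot)\wedge\frac{\omega_a^m}{m!}.
\end{equation}
For $a=1$ this is checked on the basis. In general, $\omega_a=g^*\omega$ for some $g\in\GL(V)$. Then $a=g^\dagger g$, $\rN(a)=\det g$ and $\beta_{a^{-1}}=\Lambda^2(g^{-1})\beta_1$, so \eqref{cramer} is the pullback by $g$ of the identity for $a=1$ and the vector $(g^\dagger)^{-1}u$. Being an identity of regular functions on a variety, \eqref{cramer} holds for points with values in any $k$-algebra.

Thus the left side of \eqref{cramer} is polynomial in $a$. We need this to remain true when an element commuting with $a$ is inserted in the bivector.

\begin{proposition}\label{polynomial}
Let $R$ be a commutative $k$-algebra, let $x,y\in\fg^+\otimes R$ commute, and let $u\in V\otimes R$. Put $a=1+tx$. Then the power series
\[ \rN(a)\;a^{-1}u\wedge\beta_{a^{-1}y}^{\,i}\in\Lambda^{2i+1}V\otimes R[[t]] \]
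is a polynomial in $t$ of degree at most $m$.
\end{proposition}

\begin{proof}
The series is the coefficient of $z^i$ in $P=\rN(a)\,a^{-1}u\wedge\beta^{\,i}_{a^{-1}(1+zy)}$, so it suffices to bound the degree of $P$ in $t$. We can do so over $R[[z]]$. There the binomial series $g=(1+zy)^{1/2}$ is self-adjoint, invertible, independent of $t$, and commutes with $a$. By \eqref{transform},
\[ P=\Lambda^{2i+1}(g)\big(\rN(a)\;a^{-1}g^{-1}u\wedge\beta^{\,i}_{a^{-1}}\big). \]
By \eqref{cramer}, the expression in parentheses has degree at most $m$ in $t$.
\end{proof}

\section{Spectral data map for symplectic covariants}

We keep this notation, and take $G=\Sp(V)$ and $E_i=\Hom(V,\Lambda^{2i+1}V)$.

The space $E_i^T$ has a basis indexed by the pairs $(v,I)$, where $v$ is one of the vectors $e_j,f_j$ and $I\subset\{1,\ldots,n\}\setminus\{j\}$ has $i$ elements. The corresponding map sends $v$ to $v\wedge\bigwedge_{l\in I}(e_l\wedge f_l)$ and kills the other basis vectors. The group $W$ permutes this basis transitively. The stabilizer of $(e_1,\{2,\ldots,i+1\})$ is the product of the groups of signed permutations of $\{2,\ldots,i+1\}$ and of $\{i+2,\ldots,n\}$. Taking the coordinate along this basis vector, we get an identification
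\begin{equation}\label{target}
(k[\ft^d]\otimes E_i^T)^W=S\otimes\TS^i(S^+)\otimes\TS^m(S^+).
\end{equation}

We construct the inverse of $c_{E_i}$ from a generating series, a device used for invariants in \cite{SXX}. For $q\in S$, $b\in S^+$ and $a=1+a'$ with $a'\in\fm^+$, consider
\[ \Phi(q,b,a):u\mapsto \rN(a)\;a^{-1}qu\wedge\frac{\beta^{\,i}_{a^{-1}b}}{i!}, \]
expanded formally in $a'$. Its part of degree $l$ in $a'$ is a polynomial map with values in $\Cov_G(E_i)$, linear in $q$ and homogeneous of degree $i$ in $b$. It is therefore of the form $\phi_l(q\otimes b^i\otimes (a')^l)$ for a unique linear map
\[ \phi_l:S\otimes\Sym^i(S^+)\otimes\Sym^l(\fm^+)\to\Cov_G(E_i). \]
Proposition \ref{polynomial}, applied to $R=A$, shows that $\phi_l=0$ for $l>m$. On the other hand, since $S^+=k\oplus\fm^+$, there is an isomorphism $\TS^m(S^+)\simeq\bigoplus_{l\leq m}\Sym^l(\fm^+)$ taking $(1+a')^{\otimes m}$ to $\sum_{l\leq m}(a')^l$. The maps $\phi_l$ thus assemble into a linear map
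\[ s:(k[\ft^d]\otimes E_i^T)^W\to\Cov_G(E_i) \]
such that
\begin{equation}\label{spectral}
s(q\otimes b^{\otimes i}\otimes a^{\otimes m})=\Phi(q,b,a)
\end{equation}
in each degree in $a'$. In particular \eqref{spectral} holds after extension of scalars to any $k$-algebra, provided that $a'$ has nilpotent coefficients.

\begin{theorem}\label{typeC}
The map $c_{E_i}$ is an isomorphism, with inverse $s$. Consequently $c_E$ is an isomorphism for every small representation $E$ of $\Sp_{2n}$ and every $d$.
\end{theorem}

\begin{proof}
Over $\ft^d$ we have $\rN(a)=\prod_ja(\epsilon_j)$ and $\beta_b=\sum_jb(\epsilon_j)\,e_j\wedge f_j$. Under \eqref{target}, the restriction of $\Phi(q,b,a)$ is therefore
\[ \prod_{j=1}^na(\epsilon_j)\cdot\frac{q(\epsilon_1)}{a(\epsilon_1)}\cdot\prod_{j=2}^{i+1}\frac{b(\epsilon_j)}{a(\epsilon_j)}=q\otimes b^{\otimes i}\otimes a^{\otimes m}. \]
Hence $c_{E_i}\circ s=\id$, and we must show that $s$ is surjective.

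An element of $S^-$ acts through $\fg\otimes A$, so it has trace zero and defines a symmetric tensor. By the first fundamental theorem, $\Cov_G(E_i)$ is then spanned by the covariants
\[ u\mapsto\tr(a_1)\cdots\tr(a_l)\;qu\wedge\beta_{b_1}\wedge\cdots\wedge\beta_{b_i} \]
with $l\geq 0$, $a_j\in\fm^+$, $b_j\in S^+$ and $q\in S$. By polarization we may assume that all the $b_j$ are equal to one element $b$. Extend scalars to $k[z_1,\ldots,z_l]/(z_1^2,\ldots,z_l^2)$ and put $a=\prod_j(1+z_ja_j)$. Since $\rN(a)$ is the square root of $\det(a)$ with constant term $1$, we have $\rN(a)=\prod_j(1+\frac12z_j\tr(a_j))$. By \eqref{spectral},
\[ s\big(aq\otimes(ab)^{\otimes i}\otimes a^{\otimes m}\big)(u)=\rN(a)\;qu\wedge\frac{\beta_b^i}{i!}. \]
The coefficient of $z_1\cdots z_l$ is a nonzero multiple of the given covariant. This proves the first assertion.

The highest weight of a small irreducible representation is a partition $\lambda$ of an even integer. We have $\lambda_1+\lambda_2\leq3$, since otherwise $\lambda$ dominates $2\epsilon_1+2\epsilon_2$, or $4\epsilon_1$ when $n=1$. So $\lambda$ is $(1^{2i})$ or $(2,1^{2i})$ for some $i\leq n-1$. The first occurs in $\Lambda^{2i}V\subset E_i$, and the second is the highest weight of $E_i$.
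\end{proof}

\section{Two cases outside types $A$ and $C$}

Both cases depend on the following observation, valid for every $G$ and $E$:
\begin{equation}\label{killed}
aF=0\quad\text{for all $a\in\fm$ and $F\in\Cov_G(E)$.}
\end{equation}
Indeed, the point $1+\varepsilon x_i$ of $G(A[\varepsilon]/\varepsilon^2)$ fixes $(x_1,\ldots,x_d)$. It therefore fixes $F$, which means that $x_iF=0$.

\begin{proposition}\label{typeB}
If $G=\SO(V)$ with $\dim V=2n+1$, then $c_V$ is an isomorphism.
\end{proposition}

\begin{proof}
Let $e_0,e_{\pm1},\ldots,e_{\pm n}$ be the standard basis of weight vectors. The Weyl group acts on $V^T=ke_0$ by the product of the signs, so the target of $c_V$ is $\TS^n(S^-)$. An element $b\in S^-$ is skew-adjoint, and corresponds by the bilinear form to a bivector $\beta_b$. After trivializing $\Lambda^{2n+1}V$, define $P:\Sym^n(S^-)\to\Cov_G(V)$ by
\[ (P(b_1,\ldots,b_n),u)=u\wedge\beta_{b_1}\wedge\cdots\wedge\beta_{b_n}. \]
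Over $\ft^d$ we have $\beta_b=\sum_jb(\epsilon_j)\,e_j\wedge e_{-j}$. Thus $c_V\circ P$ is a nonzero multiple of the symmetrization map, and is bijective. It remains to see that $P$ is surjective.

A multilinear covariant is an invariant tensor of odd order, so it is a sum of terms involving the determinant exactly once. It follows that $\Cov_G(V)$ is spanned by the elements $\tr(a_1)\cdots\tr(a_l)\,qP(b_1,\ldots,b_n)$ with $a_j\in\fm^+$ and $q\in S$. By \eqref{killed} we may take $q=1$. For $a\in\fm^+$, the derivation of the exterior algebra induced by $a$ sends $\beta_b$ to $2\beta_{ab}$. Hence \eqref{trace} gives
\[ \tr(a)P(b_1,\ldots,b_n)=aP(b_1,\ldots,b_n)+2\sum_jP(b_1,\ldots,ab_j,\ldots,b_n). \]
The first term on the right vanishes by \eqref{killed}. So the image of $P$ is stable under multiplication by traces, and $P$ is surjective.
\end{proof}

To treat $G_2$ we use some classical facts about $H=\Spin_7$, see \cite{Ig,HL}. Let $\fh$ be its Lie algebra, $V$ its vector representation and $\Sigma$ its spin representation. The space $\Sigma$ has an invariant quadratic form $Q$, and $H$ is transitive on each level set of $Q$ in $\Sigma\setminus\{0\}$. The stabilizer $G$ of a vector $v_0$ with $Q(v_0)=1$ is of type $G_2$. It acts irreducibly on $V$, and $\Sigma=kv_0\oplus V$ as a representation of $G$.

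\begin{proposition}\label{extend}
The restriction map $\Cov_H(V)\to\Cov_G(V)$ is surjective.
\end{proposition}

\begin{proof}
By linear reductivity it is enough to extend a $G$-equivariant morphism $F:\fg^d\to V$ to an $H$-equivariant morphism $\fh^d\to V$. We use the geometric technique of Kempf, Lascoux and Weyman \cite{Wey}. Let $\PP=\PP(\Sigma)$ and
\[ Z=\{([v],x)\in\PP\times\fh^d: x_1v=\cdots=x_dv=0\}. \]
By transitivity $\fh v=v^\perp$ for all $v\neq0$. So $Z$ is a vector bundle over $\PP$, and $\cO_Z$ has a Koszul resolution with terms $\Lambda^j\cF\otimes k[\fh^d]$, where $\cF$ is a vector bundle with a presentation
\[ 0\to\cO(-2)^d\to\cO(-1)^{8d}\to\cF\to0. \]
The bundle $\Lambda^j\cF$ has a finite left resolution whose $l$th term is a sum of copies of $\cO(-j-l)$. As $H^p(\PP,\cO(-p))=0$ for all $p\geq1$, we get $H^j(\PP,\Lambda^j\cF)=0$ for $j\geq1$. Consequently $k[\fh^d]\to H^0(Z,\cO_Z)$ is surjective. By linear reductivity again, it now suffices to extend $F$ equivariantly to $Z$.

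The open subset $Q(v)\neq0$ of $Z$ is $H\times^{G\times\{\pm1\}}\fg^d$, and the center $\{\pm1\}$ acts trivially on $V$. So $F$ extends equivariantly to this subset. Suppose that it has a pole of order $p\geq1$ along the complement, which is an irreducible divisor. Then $F'(v,x)=Q(v)^pF([v],x)$ is regular for $v\neq0$, and is nonzero at some point $(v,x)$ with $Q(v)=0$. We may assume that $v$ is a highest weight vector, of weight $\frac12(\epsilon_1+\epsilon_2+\epsilon_3)$. Let $\gamma$ be the cocharacter with $\langle\epsilon_j,\gamma\rangle=2$ for $j=1,2,3$. The $x_i$ lie in the parabolic subalgebra stabilizing $[v]$, so $\gamma(t)x$ has a limit at $t=0$. We have
\[ \gamma(t)F'(v,x)=F'(t^3v,\gamma(t)x)=t^{6p}F'(v,\gamma(t)x). \]
Since the weights of $\gamma$ on $V$ are at most $2$, this forces $F'(v,x)=0$, a contradiction.
\end{proof}

\begin{proposition}\label{typeG}
For $G$ of type $G_2$, the map $c_V$ is an isomorphism.
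\end{proposition}

\begin{proof}
The stabilizer of $e_0$ in $H$ is $\Spin_6=\SL_4$. Under this group $\Sigma=\Sigma_+\oplus\Sigma_-$ is a sum of two isotropic subspaces. Here $\Sigma_\pm$ has weights $\pm\mu_1,\ldots,\pm\mu_4$, with $\sum\mu_j=0$. The Weyl group of $H$ is $\fS_4\times\{\pm1\}$, and it acts on $e_0$ through the second factor.

Choose $v_0$ in the sum of the weight spaces of $\pm\mu_4$. Then $\ft=\ker\mu_4$ is a Cartan subalgebra of $\fg$. No root $\pm\mu_j\pm\mu_l$ of $H$ vanishes on it, so $V^T=ke_0$ and $W$ is the subgroup $\fS_3\times\{\pm1\}$. The targets $B_H$ and $B_G$ of the restriction maps for $H$ and $G$ are thus the parts of odd degree of
\[ \TS^4(S)/(p_1,\ldots,p_d)\quad\text{and}\quad\TS^3(S)/(p_1,\ldots,p_d), \]
where $p_i$ is the sum of the copies of $X_i$. The map $\TS^4(S)\to\TS^3(S)$ that evaluates the last factor at $0$ is surjective, has kernel $\TS^4(\fm)$, and sends $p_i$ to $p_i$. Hence $B_H\to B_G$ is surjective, and its kernel is spanned by the functions
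\[ h_a=\prod_{j=1}^4a(-\mu_j)-\prod_{j=1}^4a(\mu_j),\qquad a\in\fm. \]
In view of Propositions \ref{typeB} and \ref{extend}, it suffices to find, for each $a\in\fm$, a covariant $F_a\in\Cov_H(V)$ that maps to a nonzero multiple of $h_a$ and vanishes on $\fC^d_\fg$.

Let $\Omega\in(\Lambda^4\Sigma)^H$ be the Cayley form. For $u\in V$, let $D_u$ be the derivation of $\Lambda\Sigma$ extending Clifford multiplication by $u$. We define $F_a$ by
\[ (F_a,u)=\langle\Lambda^4(a)\Omega,D_u\Omega\rangle, \]
the pairing being induced by $Q$. In its standard $\SL_4$-invariant expression, $\Omega=\Omega_++\Omega_0+\Omega_-$, where $\Omega_\pm$ generates $\Lambda^4\Sigma_\pm$ and $\Omega_0\in\Lambda^2\Sigma_+\otimes\Lambda^2\Sigma_-$. Suitably scaled, $e_0$ acts on $\Sigma_\pm$ by $\pm1$, so that $D_{e_0}\Omega=4(\Omega_+-\Omega_-)$. On the Cartan subalgebra of $\fh$ we obtain $(F_a,e_0)=4\langle\Omega_+,\Omega_-\rangle h_a$, and the constant is nonzero.

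Over $\fC^d_\fg$, the element $a$ kills $v_0$ and preserves the summand $V$ of $\Sigma$. So $\Lambda^4(a)\Omega=\Lambda^4(a)\psi$, where $\psi\in(\Lambda^4V)^G$ is the component of $\Omega$ in $\Lambda^4V$. Since $V$ has multiplicity one in the $G$-module $\Lambda^4V$, the component of $D_u\Omega$ in $\Lambda^4V$ is $u\wedge\varphi$ for some $\varphi\in(\Lambda^3V)^G$. Therefore
\[ (F_a,u)=\langle\psi,\tau(a)u\wedge\Lambda^3(\tau(a))\varphi\rangle=(aF',u), \]
where $F'\in\Cov_G(V)$ is defined by $(F',w)=\langle\psi,w\wedge\Lambda^3(\tau(a))\varphi\rangle$. By \eqref{killed}, $aF'=0$.
\end{proof}

\section{Covariants vanishing on the Cartan subalgebra}

For a vector space $U$, let $A(U)$ be the quotient of $\Sym(\fg^*\otimes U)$ by the commutator relations $\fg^*\otimes\Lambda^2U$, so that $A(k^d)=k[\fC^d_\fg]$. This makes sense for a super vector space $U$ as well. The presentation shows that the part of degree $m$ of $A(U)$ is $(A_{[m]}\otimes U^{\otimes m})_{\fS_m}$, where $A_{[m]}$ is the multilinear part of $A(k^m)$. The same description applies to $\Sym(\ft^*\otimes U)$. By exactness of invariants and coinvariants, the kernel of $(A(U)\otimes E)^G\to\Sym(\ft^*\otimes U)\otimes E$ has the form
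\[ K_E(U)=\bigoplus_\nu K_{E,\nu}\otimes\mathbb S_\nu(U), \]
where the $\mathbb S_\nu$ are the Schur functors and the spaces $K_{E,\nu}$ do not depend on $U$.

Let $U$ be odd of dimension two. Then $A(U)$ is the ring of \cite{CDSW},
\[ \cR=\Lambda(\fg^*\oplus\fg^*)/([\theta,\theta],[\theta,\eta],[\eta,\eta]), \]
where $\theta,\eta$ are the two universal odd elements of $\fg$. In this case $\mathbb S_\nu(U)$ is the representation of $\GL_2$ whose highest weight is the transpose of $\nu$, and is zero if $\nu$ has more than two columns. We deduce a criterion:
\begin{quote}
$(*)$\ \ If $K_E(k^{0|2})$ contains a nonzero $\GL_2$-submodule whose elements have degree at most $p$ in $\theta$, then $c_E$ is not injective for $d\geq p$.
\end{quote}
Indeed, $K_{E,\nu}$ is then nonzero for some $\nu$ with at most $p$ rows.

Let $\fg$ be simple of rank $r$, and put $\sigma=(\theta,\eta)\in\cR$ for an invariant nondegenerate form on $\fg$. For $\mathfrak{so}_N$ we take $\sigma=\tr(\theta\eta)$. The group $\GL_2$ acts on $\sigma$ by the determinant. The next statement and the ideas of its proof are due to Witten \cite{Wi} for orthogonal groups, and to Etingof and Kac \cite{EK} for $G_2$.

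\begin{proposition}\label{nonzero}
If $\fg$ is of type $B_3$, $D_4$ or $G_2$, then $\sigma^{r+1}\neq0$.
\end{proposition}

\begin{proof}
Let $\fg=\mathfrak{so}_N$ with $N=7$ or $8$, so that $r+1=N-3$. Put $m=2N-6$. Let $M$ be the vector space with basis the perfect matchings of the $2m$ indices of $m$ matrices $x_1,\ldots,x_m$. A matching represents a product of traces of words in the $x_i$ and their transposes. By the two fundamental theorems for $\mathrm O_N$ \cite{We} and linear reductivity, $A_{[m]}^{\mathrm O_N}$ is the quotient of $M$ by three kinds of relations:
\begin{enumerate}
\item[(i)] transposing a letter changes the sign;
\item[(ii)] adjacent letters of a word commute;
\item[(iii)] $\sum_{w\in\fS_{N+1}}\mathrm{sgn}(w)\,\pi_w=0$, where $p_0,\ldots,p_N,q_0,\ldots,q_N$ are distinct indices and $\pi_w$ consists of the pairs $\{p_l,q_{w(l)}\}$ and a fixed matching of the other indices.
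\end{enumerate}
Define a linear map $\ell$ from $M$ to the exterior algebra on generators $\xi_i,\zeta_i$ ($1\leq i\leq m$) as follows. It is multiplicative on traces, kills the traces of words of length other than two, and sends $\tr(x_ix_j)$ to $\xi_i\zeta_j+\xi_j\zeta_i$, with a sign for each transpose. It is $\fS_m$-equivariant and kills (i) and (ii). Its values lie in the multilinear part, which is $(k^2)^{\otimes m}\otimes\mathrm{sgn}$. Hence $\ell$ kills every element of $M$ that is symmetric in three of the letters.

Consider a relation (iii). The fixed matching strings the letters into closed words and $N+1$ open words, whose ends are the $p_l$ and $q_l$. Since $m=2(N+1)-8$, at least eight open words consist of a single letter. Each of these has zero, one or two ends among the $p_l$, so three of them have the same number. If this number is one, we may assume that the end in question is the first index of the letter, for transposing a letter only changes $\ell$ by a sign. Exchanging two of the three letters then performs two transpositions, each within the $p_l$ or within the $q_l$. So the relation is symmetric in these letters and is killed by $\ell$.

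As $\ell(\tr(x_1x_2)\cdots\tr(x_{m-1}x_m))\neq0$, the $\fS_m$-module $A_{[m]}^{\mathrm O_N}$ has a constituent with at most two columns. Thus $\cR^{\mathrm O_N}$ is nonzero in degree $m$. This algebra is generated by traces of words in the matrices $\theta,\eta$, which satisfy $\theta^2=\eta^2=\theta\eta+\eta\theta=0$. It is therefore generated by $\sigma$, and $\sigma^{N-3}\neq0$.

Now let $\fg$ be of type $G_2$. Put $C=\Lambda\fg^*/([\theta,\theta])$, so that $\cR=(C\otimes C)/([\theta,\eta])$. The root spaces of the three highest roots span an abelian subalgebra $\fa$, which is in duality with the opposite subalgebra $\fa^-$. In the quotient $\Lambda\fa^*\otimes\Lambda(\fa^-)^*$ of $C\otimes C$, we have $\sigma=\sum\theta_\alpha\eta_\alpha$, the sum being over these three roots. The component of $[\theta,\eta]$ in $\ft\simeq\ft^*$ is $\sum\theta_\alpha\eta_\alpha\,\alpha$. It follows that $\sigma^3$ and $\sigma[\theta,\eta]$ are nonzero over $C\otimes C$.

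An invariant of bidegree $(3,3)$ in the kernel of $C\otimes C\to\cR$ has the form $([\theta,\eta],F)$ with $F\in(C_2\otimes C_2\otimes\fg)^G$. The module $C_2=\Lambda^2\fg^*/\fg^*$ is irreducible and self-dual, and its highest weight is three times a fundamental weight. The multiplicity of $\fg$ in the endomorphisms of an irreducible module is the number of fundamental weights occurring in its highest weight. Hence $F$ is a multiple of $\sigma[\theta,\eta]$. But
\[ ([\theta,\eta],[\theta,\eta])=\pm(\theta,[\eta,[\eta,\theta]])=\pm\tfrac12(\theta,[[\eta,\eta],\theta])=0 \]
in $C\otimes C$. So the kernel has no nonzero invariant of bidegree $(3,3)$, and $\sigma^3\neq0$ in $\cR$.
\end{proof}

\begin{proposition}\label{basic}
Let $\fg$ be of type $B_3$, $D_4$ or $G_2$, and let $E$ be a small irreducible representation with $\dim E\neq7$. Then $c_E$ is not injective for $d\geq r+1$.
\end{proposition}

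\begin{proof}
We list the dominant weights in the root lattice that do not dominate twice the highest short root. Apart from the trivial, the adjoint and the $7$-dimensional representations, we find nothing in type $G_2$, the module $\Lambda^4V\simeq\Lambda^3V$ in type $B_3$, and the highest weights $(2,1,1,0)$, $(2,0,0,0)$ and $(1,1,1,\pm1)$ in type $D_4$. The last three are permuted by triality, so we need only treat one of them.

In each case we will find $F,F'\in(\cR\otimes E)^G$ of the same degree $t$ such that $\langle F,F'\rangle$ is a nonzero multiple of $\sigma^t$, for an invariant pairing on $E$, and $\sigma^{r+1-t}F$ vanishes on $\ft$. Then $\sigma^{r+1-t}F\neq0$ by Proposition \ref{nonzero}. Its translates under $\GL_2$ have degree at most $r+1$ in $\theta$, so $(*)$ applies. On $\ft$ we denote by $\theta_j,\eta_j$ the coordinates of $\theta,\eta$, and we put $z_j=\theta_j\eta_j$.

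For $t=0,1,2$, take the exterior powers $F=\theta^{\wedge t}$ and $F'=\eta^{\wedge t}$ in $\cR\otimes\Lambda^t\fg$. Their pairing is a nonzero multiple of $\sigma^t$. The element $\sigma^{r+1-t}F$ has degree $r+1$ in $\theta$, so it vanishes on $\ft$. The values $t=0,1$ settle the trivial and adjoint representations. For $t=2$, both $F$ and $F'$ take values in the kernel of the bracket $\Lambda^2\fg\to\fg$. In type $D_4$ this kernel is irreducible of highest weight $(2,1,1,0)$.

In type $D_4$, the module of highest weight $(2,0,0,0)$ is the space of traceless symmetric matrices. Take $F=F'=\theta\eta-\frac18\sigma\,\id$. As $(\theta\eta)^2=0$, we have $\tr(F^2)=-\sigma^2/8$. On $\ft$, the matrix $\theta\eta$ is diagonal with entries $z_j$, and $\sigma^3z_j$ is independent of $j$. So $\sigma^3F$ vanishes on $\ft$.

In type $B_3$, take $F=F'=\beta_\theta\wedge\beta_\eta\in\cR\otimes\Lambda^4V$. Its restriction to $\ft$ is
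\[ \sum_{j<l}(\theta_j\eta_l+\theta_l\eta_j)\;e_j\wedge e_{-j}\wedge e_l\wedge e_{-l}. \]
The element $\langle F,F\rangle$ is $\mathrm O_7$-invariant, hence a multiple of $\sigma^2$. It is nonzero on $\ft$, because $(\theta_j\eta_l+\theta_l\eta_j)^2=-2z_jz_l$. Finally, as $r=3$, each term of $\sigma^2$ on $\ft$ is divisible by $z_j$ or $z_l$, and both kill $\theta_j\eta_l+\theta_l\eta_j$. So $\sigma^2F$ vanishes on $\ft$.
\end{proof}

\section{Levi subgroups and large characteristic}\label{levi}

The remaining groups are reached by an \'etale slice argument.

\begin{proposition}\label{slice}
Let $L\supset T$ be a Levi subgroup of $G$ with derived group $L'$, and let $E'\subset E$ be an irreducible $L$-submodule with a zero weight. If $c_E$ is injective for some $d$, then so is the map $c_{E'}$ of the group $L'$.
\end{proposition}

\begin{proof}
Let $\fl$ be the Lie algebra of $L$, and put $\delta(x)=\det(\mathrm{ad}\,x\,|\,\fg/\fl)$, an element of $k[\fl]^L=k[\ft]^{W_L}$. A subscript $\delta$ will denote the locus $\delta\neq0$. The centralizer in $G$ of an element of $\ft_\delta$ is connected, and so is contained in $L$. It follows that $B=k[\ft]^{W_L}[1/\delta]$ is \'etale over $B_0=k[\ft]^W=k[\fg]^G$. Moreover, the maps
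\[ G\times^L\fl_\delta\to\fg\otimes_{B_0}B,\qquad W\times^{W_L}\ft_\delta\to\ft\otimes_{B_0}B \]
are isomorphisms. Indeed, they are morphisms of \'etale schemes over $\fg$ and $\ft$ respectively, and are bijective on points by the Jordan decomposition and the remark on centralizers.

Pull these isomorphisms back along $x_1:\fC^d_\fg\to\fg$ and $x_1:\ft^d\to\ft$. Over any $k$-algebra, the conditions $x_1\in\fl_\delta$ and $[x_1,x_i]=0$ imply $x_i\in\fl$. We obtain $\fC^d_\fg\otimes_{B_0}B=G\times^L(\fC^d_\fl)_\delta$. Since invariants commute with flat base change, $c_E\otimes_{B_0}B$ is the localization at $\delta(x_1)$ of the restriction map for $L$ and $E$. This localization is therefore injective.

Let $\fz$ be the center of $\fl$, which acts trivially on $E'$, and let $K'$ be the kernel of $c_{E'}$ for $L'$. Then $k[\fz^d]\otimes K'$ is a summand of the kernel of the restriction map for $L$ and $E$. The function $\delta(x_1)$ acts on it as the nonzero polynomial $\delta|_\fz$ plus terms that raise the degree in $K'$, and hence acts injectively. As the localization vanishes, $K'=0$.
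\end{proof}

\begin{proof}[Proof of Theorem \ref{main} in characteristic zero]
Part 1 is contained in Theorem \ref{typeC} and Propositions \ref{typeA}, \ref{typeB} and \ref{typeG}. The part of $c_E$ of degree zero in $x_2,\ldots,x_d$ is the map for $d=1$. If $E$ is not small, this part is not surjective by Broer's theorem.

Let $E$ be small and not in the list. Type $G_2$ is covered by Proposition \ref{basic}. Otherwise choose $L$ of type $D_4$ if $\fg$ is simply laced, and of type $B_3$ if not. Every irreducible $L$-submodule $E'\subset E$ with a zero weight is small for $L'$, and there is at least one. By Propositions \ref{basic} and \ref{slice}, it remains to see that in types $B_n$ and $F_4$ we can choose $E'$ different from the vector representation of $B_3$.

If the long roots are weights of $E$, take a constituent having a long root of $L$ as a weight. If not, the highest weight of $E$ is zero or the highest short root. The trivial representation is clear, and the vector representation of $B_n$ is in the list. This leaves the $26$-dimensional representation of $F_4$. Its zero weight has multiplicity two and its other weights have multiplicity one. So at most one $E'$ is the vector representation, and there must be another.
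\end{proof}

\begin{proof}[Passage to large characteristic]
Take $G$ split over $\mathbb Z$ and $E$ a Weyl module, which is irreducible modulo every large prime. We show that $c_E$ is injective, or surjective, in large characteristic exactly when it is so in characteristic zero. Let $O$ be obtained from $\mathbb Z$ by inverting $|W|$ and finitely many further primes, as needed below, and put $P=O[\fg^d]$.

Over $\mathbb Q$, the ring of the commuting scheme has a finite equivariant graded resolution by modules $P\otimes M_j$, with $M_j$ of finite rank and $M_0$ trivial. By generic flatness we may assume that this resolution is defined over $O$ and stays exact over every field $k$ over $O$. In large characteristic, $P\otimes k$ and the $M_j\otimes E\otimes k$ have good filtrations, and so do their tensor products \cite[Chapter II.4]{Ja}. The modules $P\otimes M_j\otimes E\otimes k$ then have no higher $G$-cohomology, and the formation of their invariants commutes with base change from $O$ to $k$. Hence the module of covariants over $k$ is $Y\otimes_Ok$, where
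\[ Y=\mathrm{coker}\big((P\otimes M_1\otimes E)^G\to(P\otimes E)^G\big). \]
By Seshadri's theorem \cite{Se}, $P^G$ is a finitely generated $O$-algebra and $Y$ is a finite $P^G$-module. By the classical Chevalley theorem in each variable, we may assume that $(O[\ft^d]\otimes E^T)^W$ is finite over $P^G$ too. By generic flatness once more, we may assume that the kernel, image and cokernel of $Y\to(O[\ft^d]\otimes E^T)^W$ are flat over $O$. They are then free in each degree and their formation commutes with base change, which proves the claim.
\end{proof}

\end{document}
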